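\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Kb}{\overline K}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\renewcommand{\O}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\sh}{\mathrm{sh}}
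\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{Finite Quotients of Projective Space without Good Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Is the generic fiber of a smooth projective Deligne--Mumford stack over $\ZZ$ birational to a variety with potentially good reduction at $p$? We prove that for every prime $p$ the answer is ``no''. We construct a finite $p$-group $G$ such that, for a faithful representation $V$, no variety stably birational to $V/G$ has potentially good reduction at $p$. Neither does any alteration of degree prime to $p$. Earlier obstructions applied to models with stably rational special fiber; ours makes no assumption on the special fiber.

The proof produces two unramified Brauer classes which force incompatible conditions on the differential forms of the special fiber. The same method shows that for large $g$ the coarse moduli space $\overline M_g$ has no resolution of singularities that is smooth over $\ZZ_p$, or over any extension of $\ZZ_p$.
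\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper compares good reduction for stacks with good reduction for varieties. Many of the interesting objects which are smooth and proper over $\ZZ$, starting with the moduli of stable curves, are Deligne--Mumford stacks (see \cite{BE} and \cite[\S4]{Payne}). Their coarse spaces have quotient singularities, and one would like to trade them for smooth schemes. The weakest reasonable form of this wish allows one to work at a single prime, to extend the base, and to change the generic fiber birationally.

\begin{question}\label{q:main}
Let $\X$ be a connected smooth proper Deligne--Mumford stack over $\ZZ$ with projective coarse space $M$, and let $p$ be a prime. Is there a discrete valuation ring $R$ of mixed characteristic $(0,p)$, with fraction field $K$, and a smooth proper $R$-scheme $X$ such that $X_K$ is birational to $M_K$?
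\end{question}

The answer is ``yes'' if the stabilizers in characteristic $p$ have order prime to $p$, by the destackification theorem of Bergh and Rydh \cite{BR}. We show that it is ``no'' in general, already for the linear quotients that occur in Noether's problem.

\begin{theorem}\label{thm:main}
For every prime $p$ there is a finite $p$-group $G$ of nilpotency class two with the following property. Let $R$ be an integral domain of characteristic $0$ in which $p$ is not a unit, let $\Kb$ be an algebraic closure of its fraction field, and let $V$ be a faithful representation of $G$ over $\Kb$. Let $X$ be a smooth proper $R$-scheme with $X_{\Kb}$ connected.
\begin{enumerate}
\item\label{item:stable} $X_{\Kb}$ is not stably birational to $V/G$.
\item\label{item:index} More generally, if $X^\circ\subseteq X_{\Kb}$ is open and $X^\circ\to V/G$ is a dominant morphism, then every closed point of its generic fiber has degree divisible by $p$.
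\end{enumerate}
\end{theorem}

Taking $V$ to be the regular representation gives the following.

\begin{corollary}\label{cor:stack}
The stack $\X=[\PP(\ZZ[G]\oplus\ZZ)/G]$ is smooth and proper over $\ZZ$, has projective coarse space, and has trivial generic stabilizer in every characteristic. Question \ref{q:main} has a negative answer for $\X$ and $p$.
\end{corollary}

\begin{remark}[Sharpness]
Projective space has good reduction, and it maps to its quotient by $G$ with degree a power of $p$. So part (\ref{item:index}) fails if divisibility by $p$ is replaced with divisibility by any other prime.
\end{remark}

The closest earlier result is due to Ambrosi and Valloni \cite{AmV}. Using integral $p$-adic Hodge theory, they prove that if a smooth projective scheme in mixed characteristic has stably rational special fiber, then $H^3(-,\ZZ_p)$ of its geometric generic fiber is torsion-free. Linear quotients by $p$-groups are rational in characteristic $p$, while in characteristic $0$ they can have nonzero unramified Brauer group \cite{Saltman,Bogomolov}. For such groups, therefore, no smooth projective scheme is birational to the quotient on \emph{both} fibers. This leaves open the possibility of a smooth model with some other special fiber, which is what Question \ref{q:main} asks about. Theorem \ref{thm:main} rules out every special fiber, for a suitable group.

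\medskip
One can also ask for more than in Question \ref{q:main}, namely for a smooth model which maps to the coarse space. A \emph{simultaneous resolution} of an $R$-scheme $M$ is a proper birational morphism $Y\to M$ with $Y$ smooth over $R$. The obstruction of \cite{AmV} is global, and uses the rationality of the special fiber. Ours has a local version (Theorem \ref{thm:local}), which applies to the moduli of curves.

\begin{theorem}\label{thm:Mg}
For every prime $p$ there is an integer $g_0$ such that, for every $g\ge g_0$ and every discrete valuation ring $R$ of mixed characteristic $(0,p)$, the coarse moduli space $\overline M_{g,R}$ of stable curves has no simultaneous resolution.
\end{theorem}

\begin{remark}[Idea of the proof]
Suppose $X$ is a smooth proper model of $V/G$. A character $a\colon G\to\FF_p$ gives a Kummer class on $X$, hence a rational logarithmic $1$-form $\eta(a)$ on the special fiber. We arrange that $G$ has characters $u_1,v_1,u_2,v_2$ such that each $u_j\cup v_j$ is unramified on the generic fiber. By a theorem of Bloch and Kato, $\eta(u_j)\wedge\eta(v_j)$ is then a regular $2$-form. Mapping an ordinary abelian surface into $X$ shows that both of these forms are nonzero. On the other hand, we build into $G$ the relations $u_1\cup u_2=v_1\cup u_2=0$, and these prevent the two forms from being nonzero on the same irreducible variety.

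The ingredients have a history. Central extensions with prescribed cup product relations go back to Saltman \cite{Saltman} and Bogomolov \cite{Bogomolov}. The use of commuting pairs to induce unramified classes from finite groups is due to Bogomolov and Tschinkel \cite{BT02,BT17}. Bright and Newton \cite{BN} use forms on the special fiber, in particular for varieties with ordinary reduction, to study the evaluation of Brauer classes.
\end{remark}

\begin{remark}[What we do not prove]
The group $G$ comes from a compactness argument, and we give no bound for its order or for $g_0$. We do not decide Question \ref{q:main} for $\overline M_g$, since Theorem \ref{thm:Mg} concerns only models which map to the coarse space. Our results are about smoothness over a base of mixed characteristic, and say nothing about resolving wild quotient singularities over a field.
\end{remark}

\section{An unramified class which survives on the special fiber}\label{sec:H}

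The goal of this section is Proposition \ref{prop:key}, on which both theorems rest. We first recall three standard tools.

Throughout, $p$ is a fixed prime and cohomology is \'etale or Galois cohomology. We fix a primitive $p$-th root of unity $\zeta\in\Qb$, and use it to identify $\FF_p$ with $\mu_p$ and $\mu_p^{\otimes2}$ over $\QQ(\zeta)$. Thus $H^1(F,\FF_p)=F^\times/F^{\times p}$ for any field $F\supseteq\QQ(\zeta)$. If $\T$ is a torsor under a finite group $\Gamma$ and $a\colon\Gamma\to\FF_p$ is a character, we write $a_\T$ for the induced class in $H^1(-,\FF_p)$.

\subsection{Background on central extensions}\label{subsec:ext}

Let $A$ be a finite-dimensional $\FF_p$-vector space and let $S\subseteq A\times A$. Define a group $G(A,S)$ with underlying set $A^\vee\times\FF_p^S$ by
\[
(\sigma,z)(\tau,w)=\Bigl(\sigma+\tau,\ z+w+\bigl(\sigma(a)\tau(b)\bigr)_{(a,b)\in S}\Bigr).
\]
This is the central extension of $A^\vee$ by $\FF_p^S$ with classes $a\cup b\in H^2(A^\vee,\FF_p)$, for $(a,b)\in S$. Every $a\in A$ is a character of $G(A,S)$. A homomorphism to $A^\vee$ lifts to the extension if and only if it pulls these classes back to zero. This gives the following.

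\begin{lemma}\label{lem:lift}
Let $F$ be a field. A linear map $\phi\colon A\to H^1(F,\FF_p)$ has the form $a\mapsto a_\T$ for some $G(A,S)$-torsor $\T$ over $F$ if and only if $\phi(a)\cup\phi(b)=0$ for all $(a,b)\in S$.
\end{lemma}

\subsection{Background on commuting pairs}\label{subsec:pairs}

For homomorphisms $\sigma,\tau$ from an abelian group to $\FF_p$, write
\[
(\sigma\wedge\tau)(a,b)=\sigma(a)\tau(b)-\sigma(b)\tau(a).
\]
The next statement belongs to the theory of rigid elements and commuting pairs \cite{AEJ,Efrat,BT02}. It is a consequence of the case $n=1$ of the main theorem on C-pairs in \cite{Topaz}.

\begin{theorem}\label{thm:pairs}
Let $L$ be a field containing $\Qb$, and let $\sigma,\tau\in\Hom(L^\times,\FF_p)$ be linearly independent. Suppose that $(\sigma\wedge\tau)(x,1-x)=0$ for all $x\in L\smallsetminus\{0,1\}$. Then some nonzero linear combination of $\sigma$ and $\tau$ vanishes on the units of a valuation ring of $L$.
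\end{theorem}

\subsection{Background on symbols and logarithmic forms}\label{subsec:BK}

Let $R$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ containing $\zeta$, with uniformizer $\pi$, fraction field $K$, and algebraically closed residue field $k$. Let $X$ be a smooth $R$-scheme, with fibers $i\colon X_k\to X$ and $j\colon X_K\to X$.

Let $\bar x$ be a geometric point of $X_k$. Since $\pi$ is prime in the strict henselization $\O^\sh_{X,\bar x}$, every unit $f$ of $\O^\sh_{X,\bar x}[1/p]$ has the form $\pi^nf_0$ with $f_0$ a unit of $\O^\sh_{X,\bar x}$. Put
\[
\eta(f)=\dlog\bar f_0\in\Omega^1_{X_k/k,\bar x},
\]
where the bar denotes reduction modulo $\pi$. The homomorphism $\eta$ kills $K^\times$ and all $p$-th powers. In particular it does not depend on $\pi$, and it is unchanged by finite extensions of $R$.

\begin{theorem}[{Bloch--Kato \cite[Theorem 1.4 and Corollary 1.4.1]{BK}}]\label{thm:BK}
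The stalk $H^2(\O^\sh_{X,\bar x}[1/p],\FF_p)$ of the sheaf $i^*R^2j_*\FF_p$ is generated by the symbols $f\cup g$, where $f$ and $g$ are units of $\O^\sh_{X,\bar x}[1/p]$. There is a homomorphism of \'etale sheaves
\[
\rho\colon i^*R^2j_*\FF_p\longrightarrow\Omega^2_{X_k/k}
\]
such that $\rho(f\cup g)=\eta(f)\wedge\eta(g)$.
\end{theorem}

If $X$ is connected and $X_k$ is irreducible, we may take $\bar x$ over the generic point of $X_k$. We obtain a homomorphism $\eta\colon H^1(K(X),\FF_p)\to\Omega^1_{k(X_k)/k}$ such that
\begin{equation}\label{eq:cup}
a\cup b=0\quad\Longrightarrow\quad\eta(a)\wedge\eta(b)=0.
\end{equation}

\subsection{Construction of the group \texorpdfstring{$H$}{H}}\label{subsec:construct}

Fix a prime $\p$ of $\Qb$ above $p$. Let $E$ be an elliptic curve over $\Qb$ with complex multiplication by an imaginary quadratic field in which $p$ splits. Its $j$-invariant is integral, so $E$ extends to an elliptic curve $\E$ over the ring of all algebraic integers. By Deuring's criterion its reduction at $\p$ is ordinary. We may therefore choose a point $P\in E$ of order $p$ whose reduction at $\p$ is nonzero. Let $\varphi$ be a rational function on $E$ with divisor $p(P)-p(0)$. Put
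\[
L=\Qb(E\times E),\qquad u=\mathrm{pr}_1^*\varphi,\qquad v=\mathrm{pr}_2^*\varphi .
\]

\begin{lemma}\label{lem:units}
For every valuation ring $\Lambda$ of $L$, we have $u,v\in\Lambda^\times L^{\times p}$.
\end{lemma}
\begin{proof}
The valuation ring $\Lambda_0=\Lambda\cap\Qb$ contains all algebraic integers. The point $P$ extends to a $p$-torsion section of $\E_{\Lambda_0}$. Since $\Lambda_0$ is local, the Cartier divisor $p(P)-p(0)$ on $\E_{\Lambda_0}$ is principal. It is thus the divisor of $c\varphi$ for some $c\in\Qb^\times$. Locally on $\E_{\Lambda_0}$, the function $c\varphi$ is a unit times the $p$-th power of a rational function.

By properness, each projection $\spec L\to E$ extends to a morphism $\spec\Lambda\to\E_{\Lambda_0}$. Pulling back, we find that $cu$ and $cv$ lie in $\Lambda^\times L^{\times p}$. Finally, $c$ is a $p$-th power.
\end{proof}

\begin{lemma}\label{lem:certificate}
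There is a finite set $\Sigma\subseteq L\smallsetminus\{0,1\}$ with the following property. Let $A\subseteq L^\times/L^{\times p}$ be the span of $u$, $v$, and the elements $x$ and $1-x$ for $x\in\Sigma$. If $\sigma,\tau\in A^\vee$ satisfy $(\sigma\wedge\tau)(x,1-x)=0$ for all $x\in\Sigma$, then $(\sigma\wedge\tau)(u,v)=0$.
\end{lemma}
\begin{proof}
The group $\Hom(L^\times,\FF_p)$ is compact in the topology of pointwise convergence. For $a,b\in L^\times$, the set
\[
D(a,b)=\{(\sigma,\tau)\in\Hom(L^\times,\FF_p)^2\mid(\sigma\wedge\tau)(a,b)\ne0\}
\]
is open and closed. If $(\sigma,\tau)\in D(u,v)$, then $\sigma$ and $\tau$ are independent, and no nonzero combination of them kills both $u$ and $v$. By Lemma \ref{lem:units}, no nonzero combination kills the units of a valuation ring. Theorem \ref{thm:pairs} now shows that $(\sigma,\tau)\in D(x,1-x)$ for some $x$.

The compact set $D(u,v)$ is therefore covered by the sets $D(x,1-x)$ with $x$ in a finite set $\Sigma$. This $\Sigma$ has the required property, because every linear form on $A$ extends to $L^\times/L^{\times p}$.
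\end{proof}

\begin{definition}\label{def:H}
Fix $\Sigma$ and $A$ as in Lemma \ref{lem:certificate}. Let $S=\{(x,1-x)\mid x\in\Sigma\}\subseteq A\times A$, and let $H=G(A,S)$. By the Steinberg relation and Lemma \ref{lem:lift}, there is an $H$-torsor $T$ over $L$ with $a_T=a$ for all $a\in A$. We fix one.
\end{definition}

The next lemma says that $u\cup v$ is an unramified class of the group $H$.

\begin{lemma}\label{lem:unramified}
Let $Y$ be a smooth variety over an algebraically closed field containing $\Qb$, and let $\T$ be an $H$-torsor over a dense open subset $Y^\circ$. Then $u_\T\cup v_\T\in H^2(Y^\circ,\FF_p)$ extends to a class in $H^2(Y,\FF_p)$.
\end{lemma}
\begin{proof}
By purity and the Gysin sequence, it suffices to show that the residue of $u_\T\cup v_\T$ along each prime divisor $D\subseteq Y$ is zero. Let $t$ be a uniformizer at $D$ and let $\kappa$ be the function field of $D$. The residue map $\partial$ takes values in $\kappa^\times/\kappa^{\times p}$, and is given on symbols by the tame symbol.

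Let $\chi\in\Hom(\kappa^\times,\FF_p)$. For $a\in A$, represent $a_\T$ by a rational function $t^nf$ with $f$ a unit at $D$, and put $\sigma(a)=n\bmod p$ and $\tau(a)=\chi(\bar f)$. These are well-defined linear forms on $A$. Since $-1$ is a $p$-th power, the formula for the tame symbol reads
\[
\chi\bigl(\partial(a_\T\cup b_\T)\bigr)=(\sigma\wedge\tau)(a,b),
\]
up to a universal sign. By Lemma \ref{lem:lift}, the left side is zero for $(a,b)\in S$. By Lemma \ref{lem:certificate}, it is then zero for $(a,b)=(u,v)$. As $\chi$ was arbitrary, $\partial(u_\T\cup v_\T)=0$.
\end{proof}

\subsection{Nonvanishing of the associated 2-form}\label{subsec:key}

\begin{notation}\label{not:large}
Fix a number field $F_0\subseteq\Qb$ containing $\zeta$ such that $\E$ descends to its ring of integers, $P$ and $\varphi$ are defined over $F_0$, and $T$ descends to a torsor over $F_0(E\times E)$ with $u_T=u$ and $v_T=v$.

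We call a discrete valuation ring $R$ \emph{admissible} if it is complete with algebraically closed residue field $k$, and its fraction field $K$ is equipped with an embedding of $F_0$ which induces the prime below $\p$. Every discrete valuation ring of mixed characteristic $(0,p)$ is dominated by an admissible one. Finite extensions of admissible rings are admissible.

For admissible $R$, let $Z=\E_R\times_R\E_R$. Let $O$ be the strict henselization of $Z$ at the generic point of $Z_k$, and let $N$ be the fraction field of $O$. Thus $O$ is a discrete valuation ring with the same uniformizer $\pi$ as $R$, and $T$ gives an $H$-torsor $T_N$ over $N$. Replacing $R$ by a finite extension $R'$ replaces $O$ by $O\otimes_RR'$.
\end{notation}

\begin{proposition}\label{prop:key}
Let $R$ be admissible, and let $X$ be a connected smooth $R$-scheme with irreducible special fiber. Let $\T$ be an $H$-torsor over a dense open subset $X^\circ\subseteq X_K$. Suppose that there is an $R$-morphism $f\colon\spec O\to X$ which sends $\spec N$ into $X^\circ$ and pulls $\T$ back to $T_N$. Then
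\[
\eta(u_\T)\wedge\eta(v_\T)\ne0\quad\text{in }\Omega^2_{k(X_k)/k}.
\]
\end{proposition}
\begin{proof}
We first check that $\eta(u)\wedge\eta(v)\neq0$ on $Z_k$. Scale $\varphi$ so that its divisor on $\E_R$ is $p(P)-p(0)$. Its reduction $\bar\varphi$ has divisor $p(\bar P)-p(0)$. Since $\bar P\ne0$, the divisor $(\bar P)-(0)$ is not principal. So $\bar\varphi$ is not a $p$-th power, and $\dlog\bar\varphi\ne0$. The forms $\eta(u)$ and $\eta(v)$ are the pullbacks of this form under the two projections, so their product is nonzero. It stays nonzero over the residue field $\ell$ of $O$, which is separable algebraic over $k(Z_k)$.

A finite extension of $R$ preserves the hypotheses and does not affect the conclusion. By Lemma \ref{lem:unramified} applied to $X_{\Kb}$, we may therefore assume that $u_\T\cup v_\T$ extends to a class $\alpha\in H^2(X_K,\FF_p)$. By Theorem \ref{thm:BK}, this class defines a regular form
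\[
\omega=\rho(\alpha)\in H^0(X_k,\Omega^2_{X_k/k}),
\]
whose value at the generic point is $\eta(u_\T)\wedge\eta(v_\T)$. Since $X_k$ is smooth and irreducible, it is enough to show that $\omega$ is not the zero section.

Let $\bar x\colon\spec\ell\to X_k$ be the geometric point given by $f$. Then $f$ induces a local homomorphism of $R$-algebras $\O^\sh_{X,\bar x}\to O$. It fixes $\pi$ and preserves units, so it commutes with $\eta$. By Theorem \ref{thm:BK}, the restriction of $\alpha$ to $\O^\sh_{X,\bar x}[1/p]$ is a sum of symbols $\sum a_i\cup b_i$. Applying the same theorem to $Z$, we compute in $\Omega^2_{\ell/k}$:
\[
\bar x^*\omega=\sum_i\eta(f^*a_i)\wedge\eta(f^*b_i)=\rho(f^*\alpha)=\rho(u\cup v)=\eta(u)\wedge\eta(v)\ne0.
\]
Hence $\omega\ne0$.
\end{proof}

\section{Answering Question \ref{q:main} negatively}\label{sec:main}

We now combine two copies of $H$ in such a way that the conclusion of Proposition \ref{prop:key} cannot hold for both.

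\subsection{The group \texorpdfstring{$G$}{G}}

Let $(A_1,S_1,u_1,v_1)$ and $(A_2,S_2,u_2,v_2)$ be two copies of $(A,S,u,v)$, and put
\[
G=G\bigl(A_1\oplus A_2,\ S_1\cup S_2\cup\{(u_1,u_2),(v_1,u_2)\}\bigr).
\]
Here $S_1$ and $S_2$ index separate sets of coordinates. Thus $G$ is a $p$-group of class two, and it is the central extension of $H\times H$ by $\FF_p^2$ with classes $u_1\cup u_2$ and $v_1\cup u_2$.

Let $r_1,r_2\colon G\to H$ be the two projections, so that $u_j=u\circ r_j$ and $v_j=v\circ r_j$. The two new cocycles vanish identically on each of the factors $H\times1$ and $1\times H$. Extension by zero therefore gives homomorphisms $s_j\colon H\to G$ with $r_js_j=\mathrm{id}_H$.

\begin{lemma}\label{lem:exclusive}
Let $R$ be admissible, let $X$ be a connected smooth $R$-scheme with irreducible special fiber, and let $\T$ be a $G$-torsor over $K(X)$. Then at least one of the forms
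\[
\omega_j=\eta(u_{j,\T})\wedge\eta(v_{j,\T}),\qquad j=1,2,
\]
is zero.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:lift} and \eqref{eq:cup},
\[
\eta(u_{1,\T})\wedge\eta(u_{2,\T})=\eta(v_{1,\T})\wedge\eta(u_{2,\T})=0.
\]
If $\omega_1\ne0$, then $\eta(u_{1,\T})$ and $\eta(v_{1,\T})$ are linearly independent over the field $k(X_k)$. The form $\eta(u_{2,\T})$ is a multiple of each, so it is zero. Hence $\omega_2=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Part (\ref{item:stable}) follows from part (\ref{item:index}). Indeed, if $X_{\Kb}\times\PP^m$ is birational to $(V/G)\times\PP^n$, then an open subset of it maps to $V/G$ with a rational point on the generic fiber. This contradicts part (\ref{item:index}) for $X\times\PP^m$.

Suppose that part (\ref{item:index}) fails, so that the generic fiber of $X^\circ\to V/G$ has a closed point of degree $d$ prime to $p$. Spreading out this point and shrinking $X^\circ$, we obtain a dense open subset $W\subseteq V/G$, over which $V\to V/G$ is a $G$-torsor, and morphisms
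\begin{equation}\label{eq:multisection}
W'\longrightarrow X^\circ\longrightarrow W
\end{equation}
whose composite is finite \'etale of degree $d$.

\medskip
\textbf{(1: reduce to admissible $R$)} The scheme $X$ descends to a smooth proper scheme over a finitely generated subring $B\subseteq R$. The representation $V$ and the diagram \eqref{eq:multisection} descend to a finitely generated subfield $K_1\subseteq\Kb$ containing $B$. Since $p$ is not a unit in $B$, it lies in a prime ideal $\mathfrak q$. By \cite[Proposition 7.1.7]{EGA}, some discrete valuation ring of $K_1$ dominates $B_{\mathfrak q}$. After base change to an admissible ring dominating this one, we may assume that $R$ is admissible and that everything is defined over $K$.

Now $X$ is connected and proper over the complete ring $R$, so $X_k$ is connected. Being smooth, $X_k$ is irreducible. Let $\T$ be the $G$-torsor on $X^\circ$ pulled back from $W$, and let $\omega_1,\omega_2$ be the forms of Lemma \ref{lem:exclusive}. They are not affected by finite extensions of $R$. We will show that both are nonzero.

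\medskip
\textbf{(2: find a point of $X$)} Fix $j\in\{1,2\}$, and let $T'$ be the $G$-torsor over $N$ induced from $T_N$ by $s_j$. By Hilbert's Theorem 90, the twist of $V_N$ by $T'$ is a vector space over $N$. Its $N$-points are therefore Zariski dense, and one of them maps to a point $w\in W(N)$. An $N$-point of the twist is a $G$-equivariant morphism $T'\to V$. Hence the fiber of $V\to V/G$ over $w$ is isomorphic to $T'$.

The fiber of $W'\to W$ over $w$ has degree $d$. It thus has a point over a field extension $N'/N$ of degree $e$ prime to $p$. Since $O$ is strictly henselian with uniformizer $\pi$, we have $N'=N(\pi^{1/e})$. After replacing $R$ by $R[\pi^{1/e}]$, we may assume that $N'=N$. We then have a point of $X^\circ(N)$ which pulls $\T$ back to $T'$. By properness, it extends to a morphism $f\colon\spec O\to X$.

\medskip
\textbf{(3: compare the forms)} Let $\T_j$ be the $H$-torsor induced from $\T$ by $r_j$. Since $r_js_j$ is the identity, $f$ pulls $\T_j$ back to $T_N$. Proposition \ref{prop:key} gives
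\[
\omega_j=\eta(u_{\T_j})\wedge\eta(v_{\T_j})\ne0.
\]
This holds for $j=1$ and for $j=2$, contradicting Lemma \ref{lem:exclusive}. \qed

\section{Example: the moduli space of stable curves}\label{sec:Mg}

In this section we prove Theorem \ref{thm:Mg}. We show that a single point with stabilizer $H$ obstructs simultaneous resolution, and then construct a stable curve with this automorphism group.

\subsection{A local obstruction to simultaneous resolution}

\begin{theorem}\label{thm:local}
Let $R$ be admissible, and let $\X$ be a smooth separated Deligne--Mumford stack of finite type over $R$ whose special fiber has generically trivial stabilizers. Suppose there is a point $x\in\X(R)$ with $\Aut(x)=\Aut(x_k)\cong H$. Then the coarse space $M$ of $\X$ has no simultaneous resolution.
\end{theorem}
\begin{proof}
By the local structure of coarse spaces \cite[Lemma 2.2.3 and its proof]{AV}, the image of $x_k$ has an affine \'etale neighborhood $M'\to M$ such that
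\[
\X\times_MM'=[U/H],\qquad M'=U/H,
\]
with $U$ affine and smooth over $R$. Since $R$ is strictly henselian, $x$ lifts to a point $y\in U(R)$. The stabilizer of $y$ is $\Aut(x)$, so $H$ fixes $y$.

After shrinking $U$ to an invariant affine neighborhood of $y$, we may assume that $U$ and $U_k$ are irreducible. Then $M'$ is normal and $M'_k$ is irreducible. The variety $U_K$ is geometrically irreducible, since it is smooth and connected with a rational point. By the hypothesis on stabilizers, $U\to M'$ is an \'etale $H$-torsor over an open subset $M^\circ$ containing the generic point of $M'_k$.

Suppose that $Y\to M$ is a simultaneous resolution, and let $X=Y\times_MM'$. Then $X$ is smooth over $R$, and $\psi\colon X\to M'$ is proper and birational. By Zariski's main theorem the fibers of $\psi$ are connected. Hence $X_k$ is connected, and so irreducible. As $M'$ is normal, $\psi$ is an isomorphism over all points of codimension one. We may therefore shrink $M^\circ$, keeping the generic point of $M'_k$, so that $\psi$ is an isomorphism over $M^\circ$.

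Let $X^\circ=\psi^{-1}(M^\circ_K)$, and let $\T$ be the $H$-torsor on $X^\circ$ given by $U$. This torsor extends over the generic point of $X_k$, so it is trivial over the strict henselization there. Therefore
\begin{equation}\label{eq:etale}
\eta(u_\T)=\eta(v_\T)=0.
\end{equation}

Now let $U'$ be the twist of $U_N$ by $T_N$. It is a smooth irreducible $N$-variety with a finite surjection onto $M'_N$, and the fixed point $y$ gives an $N$-point of it. Consider the set of points of $U'(N)$ whose image lies in $M'(O)$. It is defined by requiring finitely many regular functions to take values in $O$, so it is open in the valuation topology. It contains $y$. Since $N$ is henselian and $U'$ is smooth and irreducible, the implicit function theorem shows that this set is Zariski dense.

We can thus find an $O$-point of $M'$ whose generic point lies in $M^\circ_K$ and lifts to $U'(N)$. The fiber of $U$ over this generic point is $T_N$. As $\psi$ is proper, the $O$-point lifts to $X$. Proposition \ref{prop:key} now gives $\eta(u_\T)\wedge\eta(v_\T)\ne0$, contradicting \eqref{eq:etale}.
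\end{proof}

\subsection{Proof of Theorem \ref{thm:Mg}}

Coarse spaces and simultaneous resolutions are compatible with extensions of discrete valuation rings, so we may assume that $R$ is admissible. In every genus at least $3$ there is a smooth curve over $k$ without nontrivial automorphisms \cite{Poonen}. The stack of stable curves is smooth with irreducible fibers \cite{DM}, so for $g\ge3$ its special fiber has generically trivial stabilizers. By Theorem \ref{thm:local}, it suffices to construct, for all large $g$, a stable curve $C$ of genus $g$ over $R$ with $\Aut(C)=\Aut(C_k)=H$.

Choose a chain $H=H_0\supset H_1\supset\dots\supset H_m=1$ with $H_{i+1}$ normal of index $p$ in $H_i$. The automorphism $z\mapsto\zeta z+1$ of $\PP^1_R$ has order $p$ and fixes $\infty$. The orbit of $0$ consists of $p$ disjoint sections, which reduce to the elements of $\FF_p$. Let $H_i$ act on $\PP^1_R$ through $H_i/H_{i+1}$ by powers of this automorphism, and put
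\[
C_i=H\times^{H_i}\PP^1_R\qquad(0\le i<m).
\]
This is a disjoint union of $p^i$ projective lines. The orbit of $[1,\infty]$ in $C_i$ is $H/H_i$, and the orbit of $[1,0]$ is $H/H_{i+1}$.

Choose smooth curves $B$ and $B'$ over $R$, of genus $3$ and $g'\ge4$ respectively, whose special fibers have no nontrivial automorphisms. Choose a section $c$ of $B'$. Choose pairwise disjoint sections $b$, $b_h$, $b'_h$ of $B$, where $h$ runs over $H\smallsetminus\{1\}$. Put $C_m=H\times B$. Let $C$ be obtained from $B'\sqcup C_0\sqcup\dots\sqcup C_m$ by gluing, for all $\gamma\in H$, the following pairs of sections to form nodes:
\begin{enumerate}
\item $c\in B'$ and $[1,\infty]\in C_0$;
\item $[\gamma,0]\in C_i$ and $[\gamma,\infty]\in C_{i+1}$, for $0\le i<m-1$;
\item $[\gamma,0]\in C_{m-1}$ and $(\gamma,b)\in C_m$;
\item\label{item:cayley} $(\gamma,b_h)\in C_m$ and $(\gamma h,b'_h)\in C_m$, for $h\ne1$.
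\end{enumerate}
The curve $C$ is connected, and each rational component carries $p+1\ge3$ nodes, so $C$ is stable. Its genus is $g'$ plus a constant depending only on $H$, so every large genus occurs. The group $H$ acts faithfully on $C$, by left multiplication on each $C_i$ and trivially on $B'$.

Let $\theta$ be an automorphism of $C_k$. It permutes the components of genus $3$. Since $B_k$ has no nontrivial automorphisms, $\theta$ acts on $H\times B_k$ by a permutation $\lambda$ of the set $H$. The nodes of type (\ref{item:cayley}) force $\lambda(\gamma h)=\lambda(\gamma)h$, so $\lambda$ is a left translation. After composing with an element of $H$, we may assume that $\theta$ is the identity on $C_{m,k}$.

If $\theta$ is the identity on $C_{i+1,k}$, then it preserves each component of $C_{i,k}$ and fixes $p$ of the $p+1$ nodes on it. It then fixes the last node too, and so is the identity on that component. By descending induction, $\theta$ is the identity on every $C_{i,k}$. It is also the identity on $B'_k$. Hence $\Aut(C_k)=H$. Since $\Aut(C)$ contains $H$ and injects into $\Aut(C_k)$, we also have $\Aut(C)=H$. \qed

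\end{document}
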